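\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\z}{\mathbf{z}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{From Planar Rosettes to Arbitrary Knots:\\ Every Knot Is a Relative Choreography}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every knot type and every sufficiently large $N$, we prove that the Newtonian $N$-body problem with equal masses has a solution in which the bodies follow one another, at equal time intervals, along a uniformly rotating curve of that type.
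The angular velocity of the curve can be made an arbitrarily small fraction of that of the bodies.
Approximate solutions along arbitrary knots were found by Buck in 1998, while exact ones were known for particular torus knots, through computer-assisted proofs.
\end{abstract}

\begin{center}
{\bf\small Key words:} {\small $N$-body problem, relative choreography, knot,\\ desingularization, uniform contraction}
\end{center}

\section{Introduction}

A \emph{choreography} is a periodic solution of the gravitational $N$-body problem in which equal masses travel along one closed curve at equal time intervals.
The best known example is the figure eight of Moore \cite{Moore} and of Chenciner and Montgomery \cite{CM}.
A \emph{relative choreography} has the same property in a uniformly rotating frame. Its positions have the form
\begin{equation}\label{eq:ansatz}
Q_j(t)=e^{\Omega tJ}\,U(t+2\pi j/N),\qquad j=1,\dots,N,
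\end{equation}
where $U:\R/2\pi\Z\to\R^3$ and $J$ generates the rotations about the vertical axis.
If $U$ is an embedding then it is a knot, and one may ask which knots occur.
Two earlier results bear directly on this question.

\begin{itemize}
\item \textbf{Knots carry approximate solutions:} Buck \cite{Buck} observed that, for large $N$, uniform motion along most smooth closed curves, knotted ones included, solves Newton's equations to leading order.
\item \textbf{Some torus knots carry exact solutions:} Calleja, Garc\'ia-Azpeitia, Lessard and Mireles James \cite{Torus} gave computer-assisted proofs of torus knot choreographies for $N=4,5,7$, among them a trefoil.
\end{itemize}

We know of no earlier exact solution of the form \eqref{eq:ansatz} along a knot which is not a torus knot.
The present work shows that there is no restriction at all on the knot type.
The precise statement is Theorem \ref{thm:main}, and its short form is the following.

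\begin{theorem}\label{thm:informal}
Every tame knot type is the curve of a relative choreography of the Newtonian $N$-body problem with equal masses, for all sufficiently large $N$.
\end{theorem}

The frame can be made to turn arbitrarily slowly in comparison with the bodies, but it does turn. We do not settle the question with $\Omega=0$, which is the setting of the examples in \cite{Torus}.

Our method comes from the proof of Marchal's conjecture by Calleja, Garc\'ia-Azpeitia, H\'enot, Lessard and Mireles James \cite{Marchal}.
They write a relative choreography as a solution of a delay equation, and blow up the vertical coordinate so that a planar limit retains information about heights.
They then add unfolding parameters, and validate a whole family of approximate solutions by one uniform contraction.
This scheme suits our problem because a vertical dilation does not change the knot type.
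Here the approximate family is built by hand, and the proof has four steps.

\begin{enumerate}
\item \textbf{Planar limit:} as $N\to\infty$, the delay equation formally reduces to an ordinary differential equation. Its periodic solutions include planar rosettes, and every knot has a diagram on one of them.

\item \textbf{Desingularization of the heights:} we magnify heights by a factor of order $\log N$. Two strands which cross at a positive magnified distance exchange a vertical impulse of fixed size, which need not suffice to hold the required crossing. A convex minimization problem singles out the crossings where the gap closes. We call them \emph{contacts}.

\item \textbf{Desingularization at the contacts:} at a contact we synchronize the two strands, so that the bodies nearly collide in pairs. This supplies the missing impulse. The velocities change by an amount of order one on the way to the encounter, and an ordinary differential equation in the logarithm of the distance describes the change.

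\item \textbf{Uniform contraction:} we allow artificial jumps at finitely many times, and solve the resulting functional equation uniformly in a finite set of parameters. We then choose the parameters so that all jumps vanish.
\end{enumerate}

Section \ref{sec:setup} carries out the first three steps and states the functional equation.
Section \ref{sec:contraction} contains the estimates for the contraction.
Section \ref{sec:proof} identifies the knot type, and Section \ref{sec:future} lists some remaining questions.

\subsection{Some historical remarks}

Prescribing the topology of a periodic solution is difficult because Newtonian collisions have finite action, so that a minimizing sequence can leave its homotopy class.
In the plane, Yu \cite{Yu} overcame this for the linear chain choreographies.
Moeckel and Montgomery \cite{MM} realized every reduced free homotopy class of three nearly equal masses by dynamical methods.
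Knots pose a further difficulty: the curve can pass through itself without any collision.

In space, Chenciner and F\'ejoz \cite{CF} studied the relative choreographies which bifurcate vertically from the regular polygon.
Arioli, Barutello and Terracini \cite{ABT}, and recently Sakaguchi \cite{Sakaguchi}, obtained relative choreographies as mountain pass solutions.
These constructions do not allow the knot type to be prescribed.

In Buck's approximation the force is dominated by a term proportional to the curvature and to $\log N$. That term does not select a shape, so it does not indicate which curves are close to exact solutions.
For potentials weaker than Newton's, Castaneira, Padilla and S\'anchez-Morgado \cite{CPS} derived a continuum limit, and mentioned topologically nontrivial solutions among their open problems.

We borrow two further ideas.
Orbits built from near collisions are Poincar\'e's solutions of the second species; see Bolotin and MacKay \cite{BM} and Bolotin \cite{Bolotin}. Their theorems concern a fixed number of bodies, so we prove the estimates we need.
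The fact that every knot lies above the projection of a torus knot is due to Lamm \cite{Lamm} and Manturov \cite{Manturov}. Koseleff and Pecker \cite{KP} used it to realize all knots as billiard trajectories.

\section{Reformulation as a functional equation}\label{sec:setup}

We write $x=(x^H,x^V)\in\R^2\times\R$ for the horizontal and vertical parts of a vector. We set $\bar Ix=(x^H,0)$, $J(x_1,x_2,x_3)=(-x_2,x_1,0)$ and $\z=(0,0,1)$. Let
\[
h=\frac{2\pi}{N},\qquad a=\frac1{\log(1/h)}.
\]
After a dilation of space, we may assume that the gravitational constant is $1$ and that all masses equal $ah$.

\subsection{Symmetry reduction}

Following \cite{Marchal}, we put $U=L_au$ in \eqref{eq:ansatz}, where $L_a=\operatorname{diag}(1,1,a)$.
With $f_a(x)=x/|L_ax|^3$, Newton's equations become
\begin{equation}\label{eq:delay}
\ddot u=ah\sum_{j=1}^{N-1}f_a\big(u(t+jh)-u(t)\big)-2\Omega J\dot u+\Omega^2\bar Iu .
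\end{equation}
Let $\delta>0$ be small. For $1\le j\le\delta/h$, set $\mu_j=a/j$, $y_j=a\log(1/(jh))$ and
\[
E_jv(t)=\frac1{jh}\int_t^{t+jh}v,\qquad E_j^*v(t)=\frac1{jh}\int_{t-jh}^tv .
\]
The map $f_a$ is odd and homogeneous of degree $-2$. Hence the terms $j$ and $N-j$ in \eqref{eq:delay} add up to $\mu_j\frac d{dt}E_j^*f_a(E_j\dot u)$.
The gravitational term is therefore $\frac d{dt}\cA(\dot u)+\cB(u)$, where
\[
\cA(v)=\sum_{j\le\delta/h}\mu_jE_j^*f_a(E_jv),\qquad
\cB(u)=ah\sum_{\delta<jh<2\pi-\delta}f_a\big(u(t+jh)-u(t)\big).
\]
Sums with weights $\mu_j$ are Riemann sums in the variable $y_j$, because
\begin{equation}\label{eq:riemann}
\sum_{y_j\le y}\mu_j=y+O(a),\qquad 0\le y\le1 .
\end{equation}
In particular, with $\Pi(v)=v-f_0(v)$, the formal limit of \eqref{eq:delay} is
\begin{equation}\label{eq:limit}
\tfrac d{dt}\Pi(\dot u)=-2\Omega J\dot u+\Omega^2\bar Iu .
\end{equation}
At a horizontal vector $v$, the matrix $Df_0(v)$ has the eigenvalue $-2|v|^{-3}$ along $v$, and the eigenvalue $|v|^{-3}$ on $v^\perp$. We work with speeds $|v|>1$, for which $D\Pi(v)$ is positive definite.

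\subsection{Planar rosettes}

For coprime $p,q\ge2$, let $S(p,q)$ be the plane curve with polar equation $r=2+\cos(q\vartheta/p)$, $\vartheta\in\R/2\pi p\Z$.
It is the standard projection of the $(p,q)$ torus knot as a closed $p$-braid, and its only singularities are transverse double points.
We say that it \emph{carries} a knot type if some choice of overcrossings gives a diagram of that type.

\begin{lemma}\label{lem:diagram}
Every knot type is carried by curves $S(p,q)$ with $q<p$ and $q/p$ arbitrarily close to $1$.
\end{lemma}

\begin{proof}
By \cite{Manturov}, every knot is the closure of a braid obtained from a standard torus braid by changing crossings. So it is carried by some $S(p_0,q_0)$.

A knot carried by $S(p,q)$ is carried by $S(p,q+p)$. Indeed, the added piece is the projection of a full twist, which becomes the trivial braid if each strand is placed at its own level.

It is also carried by $S(p+q,q)$. After a monotone change of the radial coordinate, $S(p,q)$ is the path of slope $\pm1$ on the cylinder $(\R/2\pi\Z)\times[0,\pi p/q]$ which reflects at the boundary.
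Raising the upper boundary by $\pi$ gives $S(p+q,q)$. This inserts a simple closed loop at each of the $q$ upper vertices, and away from their base points these loops meet only one another.
Place each loop at its own level. The loops can then be removed by isotopies, starting from the highest.

Thus the knot is carried by $S(p_0+q,q)$ for all $q=q_0+lp_0$, $l\ge0$.
\end{proof}

We identify the horizontal plane with $\mathbb C$. For $0<\omega<1$, the circle $R(\omega)e^{ipt}$ with $R(\omega)=\omega^{-2/3}/p$ solves \eqref{eq:limit} for $\Omega=p(\omega-1)$. Define $\nu_0(\omega)>0$ by
\[
\nu_0(\omega)^2=\frac{\omega^2(1+5\omega)}{(1+\omega)(1+2\omega^2)} .
\]
The factors $\omega^2/(1+2\omega^2)$ and $(1+5\omega)/(1+\omega)$ have positive derivatives, so $\nu_0$ is an increasing diffeomorphism of $(0,1)$.
For $q<p$, let $\omega_0$ be the solution of $\nu_0(\omega_0)=q/p$. It is an algebraic number.

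\begin{lemma}\label{lem:rosette}
Equation \eqref{eq:limit} has a smooth planar $2\pi$-periodic solution $\gamma$, for a frequency $\Omega_*$ arbitrarily close to $p(\omega_0-1)$, with the following properties.
\begin{enumerate}
\item[(i)] We have $|\dot\gamma|>1$, the functions $J\gamma$ and $\dot\gamma$ are linearly independent, and $\gamma$ winds $p$ times around the origin. It is isotopic to $S(p,q)$ through curves whose only singularities are transverse double points. At each double point $\gamma(s_e)=\gamma(t_e)$, $e\in E$, there are orthonormal vectors $n_e,n_e^\perp$ with
\[
\dot\gamma(s_e)=\alpha_en_e+\beta_en_e^\perp,\qquad \dot\gamma(t_e)=\alpha_en_e-\beta_en_e^\perp,\qquad0<\beta_e<\alpha_e .
\]
\item[(ii)] There is a bounded linear map $\cN:L^1\times\R\to\R^3$ such that, for every $\kappa\in\R^E$, the planar problem
\begin{equation}\label{eq:linear}
\begin{gathered}
\tfrac d{dt}\big(D\Pi(\dot\gamma)\dot w\big)+2\Omega_*J\dot w-\Omega_*^2w+2\hat\Omega(J\dot\gamma-\Omega_*\gamma)\\
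=\hat\lambda_1J\gamma+\hat\lambda_2\dot\gamma+\sum_e\kappa_en_e(\delta_{s_e}-\delta_{t_e}),\qquad \cN(w,\hat\Omega)=0,
\end{gathered}
\end{equation}
has a unique solution $(w,\hat\Omega,\hat\lambda_1,\hat\lambda_2)\in H^1\times\R^3$. Here $\delta_s$ is the Dirac mass at $s$. All principal minors of the matrix $\kappa\mapsto\big(n_e\cdot(w(s_e)-w(t_e))\big)_{e\in E}$ are nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In the plane, \eqref{eq:limit} has the Lagrangian $\frac12|\dot u+i\Omega u|^2+|\dot u|^{-1}$.
Put $u=R(\omega)e^{ipt}(1+Z_1+iZ_2)$ and let primes denote derivatives in $pt$.
Up to a total derivative and a positive factor, the quadratic part of the Lagrangian is
\[
\tfrac12(1-\omega^2)Z_1'^2+\tfrac12(1+2\omega^2)Z_2'^2+\tfrac32\omega^2Z_1^2+(2\omega+\omega^2)Z_1Z_2' .
\]
So the linearization $\cL_\omega$ acts on the mode $e^{int}$, with $\nu=n/p$, by the matrix
\begin{equation}\label{eq:symbol}
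\begin{pmatrix}(1-\omega^2)\nu^2+3\omega^2& i\nu(2\omega+\omega^2)\\-i\nu(2\omega+\omega^2)&(1+2\omega^2)\nu^2\end{pmatrix}.
\end{equation}
Its determinant is $(1-\omega^2)(1+2\omega^2)\nu^2(\nu^2-\nu_0(\omega)^2)$.
Restrict to functions of period $2\pi/q$ with $Z_1$ even and $Z_2$ odd.
The kernel of $\cL_{\omega_0}$ is then spanned by $Z_*=(\cos qt,c\sin qt)$, with $c$ algebraic, and $\langle\partial_\omega\cL Z_*,Z_*\rangle\ne0$ because $\nu_0'\neq0$.
The theorem on bifurcation from a simple eigenvalue \cite{CR} gives solutions $Z=AZ_*+O(A^2)$ in $C^2$, with $\omega=\omega_0+O(A)$.
We take for $\gamma$ the solution with a small amplitude $A>0$.

As a function of the polar angle, its radius is $R(\omega)(1+A\cos(q\vartheta/p)+O(A^2))$ in $C^1$.
Hence its double points continue those of $S(p,q)$. In the limit $A\to0$ they satisfy
\begin{equation}\label{eq:times}
t_e-s_e\in\tfrac{2\pi}p\Z,\qquad t_e+s_e\in\tfrac{2\pi}q\Z .
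\end{equation}
Each reversal $t\mapsto2\pi l/q-t$ acts on $\gamma$ as a reflection in a line through the origin. By local uniqueness of the double points, one such reversal exchanges $s_e$ and $t_e$.
So the two velocities have equal azimuthal components and opposite radial components, the latter of size $O(A)$.
This proves (i), with $n_e$ the azimuthal unit vector.

(ii) Write $(w,\hat\Omega)$ in terms of a variation $(Y,\hat\omega)$ of $(Z,\omega)$. Let $\cN$ consist of the mean of $Y_2$ and the coefficients of $\cos qt$ and $\sin qt$ in $Y_1$.
In these coordinates, $J\gamma$ tends to $(0,1)$ and $(\dot\gamma-pJ\gamma)/A$ tends to $\dot Z_*$ as $A\to0$. The derivative of the equation in $\omega$, divided by $A$, tends to $\partial_\omega\cL Z_*$.
After the corresponding change of scalar unknowns, \eqref{eq:linear} converges, in the norm of operators $H^1\times\R^3\to H^{-1}\times\R^3$, to
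\[
\cL_{\omega_0}Y+l_0(0,1)+l_1\dot Z_*+l_2\,\partial_\omega\cL Z_*=\Big(0,\sum_e\kappa_e(\delta_{s_e}-\delta_{t_e})\Big),\qquad\cN=0,
\]
up to a nonzero constant factor on the right.
The kernel and cokernel of $\cL_{\omega_0}$ are spanned by $(0,1)$, $\dot Z_*$ and $Z_*$. The map $\cN$ is injective on the kernel, and the three added columns pair with this basis in an invertible diagonal matrix.
So the limit problem is uniquely solvable, and the same holds for small $A$.

The contribution of $\hat\omega$ to $w$ is a multiple of $\gamma$, and drops out of $w(s_e)-w(t_e)$.
It therefore suffices to examine the limit matrix $\kappa\mapsto(Y_2(s_e)-Y_2(t_e))_e$.
The mode $n=0$ contributes nothing.
By \eqref{eq:times}, the modes $\pm q$ contribute algebraic numbers divided by $\pi$.
For the other modes, the lower right entry of the inverse of \eqref{eq:symbol} is $c_1/n^2+c_2/(n^2-q^2)$, with $c_1\ne0$ and $c_2$ algebraic.
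For $0\le x\le2\pi$ and $B_2(x)=x^2-x+\frac16$,
\begin{align*}
\frac1{2\pi}\sum_{n\ne0,\pm q}\frac{e^{inx}}{n^2}&=\pi B_2\Big(\frac x{2\pi}\Big)-\frac{\cos qx}{\pi q^2},\\
\frac1{2\pi}\sum_{n\ne0,\pm q}\frac{e^{inx}}{n^2-q^2}&=\frac{(x-\pi)\sin qx}{2\pi q}+\frac{2+\cos qx}{4\pi q^2}.
\end{align*}
We use these at rational multiples $x$ of $\pi$. The limit matrix is thus $\pi c_1M_0+M_1+\pi^{-1}M_2$, where the $M_i$ have algebraic entries and
\[
\kappa\cdot M_0\kappa=\frac1{2\pi^2}\sum_{n\ne0}\frac1{n^2}\Big|\sum_e\kappa_e(e^{ins_e}-e^{int_e})\Big|^2 .
\]
The times $s_e,t_e$ are all distinct, so $M_0$ is positive definite.
Each principal minor is therefore the value at $\pi$ of a nonzero Laurent polynomial with algebraic coefficients. It does not vanish, because $\pi$ is transcendental.
\end{proof}

From now on we fix $\gamma$ and arbitrary signs $\sigma_e=\pm1$. We want the strand through $s_e$ to pass above the strand through $t_e$ exactly when $\sigma_e=1$.

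\subsection{Desingularization}

\subsubsection{Heights}

Set $\chi_e=2\pi/|\dot\gamma(s_e)\times\dot\gamma(t_e)|$. This will be the vertical impulse exchanged by two strands of $u$ which cross at different heights.

\begin{lemma}\label{lem:heights}
There are a function $\zeta\in H^1(\R/2\pi\Z)$ of mean zero and numbers $F_e$ such that
\[
\tfrac d{dt}\big((1-|\dot\gamma|^{-3})\dot\zeta\big)=-\sum_eF_e(\delta_{s_e}-\delta_{t_e}),
\]
and such that each double point is of one of two kinds:
\begin{align*}
\text{open:}\quad&\sigma_e(\zeta(s_e)-\zeta(t_e))>0\ \text{ and }\ \sigma_eF_e=\chi_e;\\
\text{contact:}\quad&\zeta(s_e)=\zeta(t_e)\ \text{ and }\ \sigma_eF_e\ge\chi_e .
\end{align*}
\end{lemma}

\begin{proof}
Minimize $\frac12\int(1-|\dot\gamma|^{-3})\dot\zeta^2-\sum_e\chi_e\sigma_e(\zeta(s_e)-\zeta(t_e))$ over the functions of mean zero with $\sigma_e(\zeta(s_e)-\zeta(t_e))\ge0$ for all $e$.
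The functional is coercive and strictly convex, and the constraints are linear. The numbers $\sigma_eF_e-\chi_e$ are their nonnegative Lagrange multipliers.
\end{proof}

\subsubsection{Corners}

Near a corner or a contact, the velocity at time $\tau$ from it will depend essentially on the sign of $\tau$ and on $y=a\log(1/|\tau|)\in[0,1]$. We write it as $v^\pm(y)$.
The equation that governs it, as Lemma \ref{lem:Y} will confirm, is
\begin{equation}\label{eq:corner}
v^\pm(y)-(1-y)f_0(v^\pm(y))=\Pi(v^\pm(0))+\int_0^y\big(\Phi(v^-,v^+)+X^\pm\big)\,dy' ,
\end{equation}
where $\Phi(v^-,v^+)=\int_0^1f_0(xv^-+(1-x)v^+)\,dx$.
For a single strand we take $X^\pm=0$. At a contact there are two strands $v_1^\pm,v_2^\pm$. Each satisfies \eqref{eq:corner}, with
\[
X_1^\pm=\pm\int_\R f_0\big(\pm v_1^\pm-x\,v_2^{\sgn x}\big)\,dx ,
\]
and with $X_2^\pm$ defined by exchanging the indices.
Differentiation turns \eqref{eq:corner} into a smooth ordinary differential equation near the solutions considered below. Its horizontal part is closed, and its vertical part is linear in the vertical variables.

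Let $j(y)$ be the left side of \eqref{eq:corner} for the sign $+$, minus that for the sign $-$. Thus $j(0)$ is the jump of $\Pi(v(0))$, and $j(1)$ is the jump of $v(1)$.

\begin{lemma}\label{lem:corner}
Let $\varepsilon$ be small. Assume that the initial data have bounded vertical parts, and horizontal parts within $O(\varepsilon)$ of a value of $\dot\gamma$; at a contact these values are $\dot\gamma(s_e)$ and $\dot\gamma(t_e)$. Then \eqref{eq:corner} has a solution on $[0,1]$, and the following hold.
\begin{enumerate}
\item[(i)] For a single strand, the horizontal parts vary by $O(\varepsilon)$, and $j(1)=j(0)$.
\item[(ii)] At a contact, the horizontal parts for the two strands stay within $O(\varepsilon)$ of
\begin{equation}\label{eq:straight}
V(y)\big(\cos\psi(y)\,n_e+\sin\psi(y)\,n_e^\perp\big),\qquad V(y)\big(\cos\psi(y)\,n_e-\sin\psi(y)\,n_e^\perp\big),
\end{equation}
where $V\ge|\dot\gamma(s_e)|$ and $0<\psi<\pi/4$ depend only on $\gamma$ and $e$.
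There is an invertible linear map $\cR_e$, preserving the horizontal and vertical subspaces, such that $(j_1,j_2)(1)=\cR_e(j_1,j_2)(0)$ up to an error which is $O(\varepsilon^2)$ horizontally and $O(\varepsilon)$ vertically.
It multiplies $(n_e,-n_e)$ and $(\z,-\z)$ by positive numbers $\rho_e$ and $\rho_e'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $j'=X^+-X^-$. For a single strand this vanishes, and data with $v^+=v^-$ give constant solutions. Smooth dependence on the data gives (i).

At a contact, the set where $v_i^+=v_i^-$ for $i=1,2$ is invariant. For horizontal vectors in this set, $X_1^\pm=2n/(|v_2||n|^2)$, where $n$ is the component of $v_1$ orthogonal to $v_2$.
Substituting \eqref{eq:straight} gives
\[
\big(1+2(1-y)V^{-3}\big)V'=2V^{-2},\qquad\big(1-(1-y)V^{-3}\big)\psi'=2V^{-3}\cot2\psi .
\]
Since $V(0)>1$ and $0<\psi(0)<\pi/4$, the solution exists on $[0,1]$, both functions increase, and $\psi<\pi/4$. Nearby data give nearby solutions.

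The expression $X^+-X^-$ vanishes when $j_1=j_2=0$. So the linearization along \eqref{eq:straight} induces a linear equation for $(j_1,j_2)$, whose horizontal and vertical parts decouple.
Let $\cR_e$ be its flow from $0$ to $1$. The horizontal error bound is Taylor's formula. The vertical one holds because the vertical equation is linear, with coefficients perturbed by $O(\varepsilon)$.

The substitution $x\mapsto1/x$ shows that $\int_0^\infty f_0(v-xv')\,dx$ is antisymmetric in $(v,v')$. Hence $j_1+j_2$ is conserved.
The linear equation also commutes with $(j_1,j_2)\mapsto(\Sigma j_2,\Sigma j_1)$, where $\Sigma$ is the reflection which reverses $n_e^\perp$.
The pairs which are odd under this symmetry and satisfy $j_1+j_2=0$ are spanned by $(n_e,-n_e)$ and $(\z,-\z)$.
Each of these two lines is therefore invariant, and a scalar linear flow multiplies by a positive number.
\end{proof}

We denote by $\Delta_e$ the second vector in \eqref{eq:straight} minus the first, at $y=1$. It is nonzero and orthogonal to $n_e$.
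Let $w_*$ solve \eqref{eq:linear} with coefficients $1/\rho_e$ at the contacts and $0$ at the open points, and set
\[
d_e=n_e\cdot\big(w_*(s_e)-w_*(t_e)\big)/\alpha_e .
\]

\subsection{Zero-finding problem}

Take $\delta$ small compared with the distances between the times $s_e,t_e$. Add finitely many \emph{ordinary} times, so that consecutive times are less than $\delta$ apart.
Each of these reference times $\theta^\circ$ will be moved slightly, to a \emph{node} $\theta$.
The nodes, and the midpoints between consecutive nodes, cut the circle into \emph{cells}. Each cell has a node $\theta$ at one end and a midpoint $m$ at the other.

Let $\varepsilon>0$ be small. We introduce a vector $\xi$ of parameters, consisting of the hatted quantities, heights and numbers in the following list.
\begin{itemize}
\item The frequency is $\Omega=\Omega_*+\varepsilon\hat\Omega$. The unfolding parameters are $\lambda_1=\varepsilon\hat\lambda_1$, $\lambda_2=\varepsilon\hat\lambda_2$ and $\lambda_3$.
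\item Each midpoint has a momentum $c_m$, with $c_m^H=\Pi(\dot\gamma(m))+\varepsilon\hat c_m$ and $c_m^V$ free.
\item Each node has a time $\theta=\theta^\circ+\varepsilon\hat\theta$ and a position $x_\theta$, with $x_\theta^H=\gamma(\theta^\circ)+\varepsilon\hat x_\theta$ and $x_\theta^V$ free. At ordinary nodes $\hat\theta=0$. The two nodes of a double point share $\hat x_\theta$.
\item The two nodes of a contact also share $x_\theta^V$. Their time difference is fixed, equal to the multiple of $h$ nearest to $t_e-s_e+\varepsilon d_e$. A contact has two more parameters $\kappa_e$ and $\varphi_e$, which define an impulse and an offset
\begin{equation}\label{eq:offset}
I_e=\varepsilon\kappa_en_e+\varphi_e\z,\qquad b_e=\frac{2ah}{|\Delta_e|\,\varepsilon^2\kappa_e^2}\,I_e .
\end{equation}
\end{itemize}

Given $v\in L^\infty(\R/2\pi\Z,\R^3)$, define $u(t)=x_\theta+\int_\theta^tv$ on the two cells adjacent to $\theta$. If $\theta$ is the second node of a contact, the one near $t_e$, add $b_e$ to this expression. Set
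\[
\cC(u)=-2\Omega J\dot u+\Omega^2\bar Iu+\lambda_1J\gamma+\lambda_2\dot\gamma+\lambda_3\z ,
\]
and, on each cell,
\begin{equation}\label{eq:F}
F(v,\xi)(t)=v(t)-\cA(v)(t)-c_m-\int_m^t\big(\cB(u)+\cC(u)\big).
\end{equation}
A zero $v$ of $F$ is continuous except at the nodes. To it we attach the list
\begin{equation}\label{eq:Psi}
\Psi=\Big(\text{jumps of $v$ at nodes},\ \text{jumps of $u$ at midpoints},\ \cN(u^H-\gamma,\Omega-\Omega_*),\ \textstyle\int u^V\Big),
\end{equation}
in which the horizontal jumps and the value of $\cN$ are divided by $\varepsilon$.
Both $\Psi$ and $\xi$ have six components per node, and four more.

\begin{lemma}\label{lem:unfold}
Suppose that $F(v,\xi)=0$, that $\Psi=0$, that $u$ is collision-free, and that $u^H$ is close to $\gamma$ in $W^{1,1}$. Then $\lambda_1=\lambda_2=\lambda_3=0$, and $u$ solves \eqref{eq:delay}.
\end{lemma}

\begin{proof}
The function $u$ is $C^1$, and it solves \eqref{eq:delay} with the three unfolding terms added.
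Multiply the equation for $U=L_au$ by $\z$, by $JU$ and by $\dot U$, and integrate over a period.
The terms of \eqref{eq:delay} contribute zero, by invariance under vertical translations, rotations and time shifts.
Hence $\lambda_3=0$, and $\lambda_1J\gamma+\lambda_2\dot\gamma$ is orthogonal to $Ju^H$ and $\dot u^H$.
The matrix of these two conditions is close to the Gram matrix of $J\gamma$ and $\dot\gamma$, which is invertible.
\end{proof}

The \emph{outer solution} $g$ is defined on each cell by
\[
\tfrac d{dt}\Pi(\dot g)=\cC(g),\qquad g(\theta)=x_\theta,\qquad\Pi(\dot g(m))=c_m .
\]
Since $D\Pi$ is invertible along $\dot\gamma$ and the cells are short, this problem has a solution which depends smoothly on the data, with $g^H=\gamma$ when $\varepsilon=0$. Thus
\[
g^H=\gamma+\varepsilon w+O(\varepsilon^2),\qquad g^V=z+O(\varepsilon).
\]
On each cell, $w$ solves the differential equation in \eqref{eq:linear} without Dirac masses, and $\frac d{dt}((1-|\dot\gamma|^{-3})\dot z)=\lambda_3$.

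Let $[\Pi]_\theta$ be the jump of $\Pi(\dot g)$ at $\theta$. Define $\Psi_{\rm out}$ as in \eqref{eq:Psi}, with $g$ in place of $u$, and with the jumps of $v$ replaced by
\begin{equation}\label{eq:jumps}
\begin{cases}
[\Pi]_\theta&\text{at an ordinary node},\\
([\Pi]_\theta,[\Pi]_{\theta'})+\sigma_e\chi_e(\z,-\z)&\text{at the nodes $\theta,\theta'$ of an open point},\\
\cR_e([\Pi]_\theta,[\Pi]_{\theta'})-(I_e,-I_e)&\text{at the nodes $\theta,\theta'$ of a contact}.
\end{cases}
\end{equation}

\begin{lemma}\label{lem:affine}
For bounded $\xi$ we have $\Psi_{\rm out}=\Psi_0(\xi)+O(\varepsilon+h/\varepsilon)$, where $\Psi_0$ is an invertible affine map independent of $\varepsilon$ and $N$.
At its zero $\xi_*$, every contact has $\kappa_e=1$ and $\sigma_e\varphi_e<0$, and every open point has $\sigma_e(x_\theta^V-x_{\theta'}^V)>0$.
\end{lemma}

\begin{proof}
The expansion follows from that of $g$. It remains to show that $\Psi_0$ has exactly one zero, and to identify it.

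The horizontal equations say that $w$ is continuous and solves \eqref{eq:linear}, with coefficients $\kappa_e/\rho_e$ at contacts and $0$ at open points.
That two nodes share their horizontal position means that
\[
w(s_e)+\hat\theta\,\dot\gamma(s_e)=w(t_e)+\hat\theta'\,\dot\gamma(t_e).
\]
This determines $\hat\theta$ and $\hat\theta'$ from $w$, and gives $\alpha_e(\hat\theta'-\hat\theta)=n_e\cdot(w(s_e)-w(t_e))$.
At contacts $\hat\theta'-\hat\theta=d_e$. The principal minor indexed by the contacts is nonzero, so the only solution is $\kappa_e=1$, $w=w_*$.

The vertical equations are solved by $z=\zeta$, $\lambda_3=0$ and $\varphi_e=-\rho_e'F_e$.
For the difference of two solutions, integrating the equation gives $\lambda_3=0$. Multiplying it by $z$ then gives $\int(1-|\dot\gamma|^{-3})\dot z^2=0$, because $z(s_e)=z(t_e)$ at contacts. The mean of $z$ is zero, so the solution is unique.
\end{proof}

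We fix a closed ball $\fB$ centered at $\xi_*$ on which $\kappa_e>1/2$ and the strict inequalities of Lemma \ref{lem:affine} hold.

\section{Existence of a family of solutions of the functional equation}\label{sec:contraction}

The constants are chosen in the following order: $\delta$ small, the ball $\fB$, a weight exponent $k$ large, a radius $r$ small, $\varepsilon$ small, and $N$ large.
The letter $C$ denotes constants which depend only on $\gamma$ and the signs $\sigma_e$.
Constants in $O(\cdot)$ may also depend on $\delta$, $\fB$ and $k$.
The symbol $o(1)$ refers to $N\to\infty$ with everything else fixed.
All estimates are uniform in $t$ and in $\xi\in\fB$.
We write $\err$ for any vector with
\[
\err^H=O(\varepsilon^2)+o(1),\qquad\err^V=O(\varepsilon)+o(1).
\]

\subsection{Choice of norms}

On a cell with node $\theta$, write $t=\theta+\tau$ and set
\[
y(t)=a\log\frac1{|\tau|+h},\qquad W(t)=e^{ky(t)}=(|\tau|+h)^{-ka},\qquad\|\phi\|=\sup\frac{|\phi|}W .
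\]
Since $1\le W\le e^k$, this norm is equivalent to the supremum norm, uniformly in $N$.
The purpose of the weight is the inequality
\begin{equation}\label{eq:volterra}
\Big|\int_m^t\frac{aW}{|\tau|+h}\Big|\le\frac{W(t)}k .
\end{equation}
As $ka\to0$, the mean of $W$ over an interval of length $\ell\le2\delta$ containing $t$ is at most $2\min(W(t),\ell^{-ka})$ for large $N$. Indeed, the second bound follows by integration. It implies the first if $|\tau|+h\le2\ell$, and otherwise $W$ is almost constant on the interval.

Let $P_j=E_j^*E_j$, which is the convolution with a triangular kernel supported in $[-jh,jh]$. We obtain
\begin{equation}\label{eq:Pj}
P_jW(t)\le4e^{k\min(y(t),y_j)} .
\end{equation}
Call $j$ \emph{fine} at $t$ if $y_j>y(t)+\sqrt a$, and \emph{coarse} otherwise.
For fine $j$ we have $jh=o(|\tau|)$. For the coarse ones, \eqref{eq:riemann} gives
\begin{equation}\label{eq:coarse}
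\sum_{j\text{ coarse}}\mu_je^{k\min(y(t),y_j)}\le\big(1/k+o(1)\big)W(t).
\end{equation}

\subsection{The approximate solution}

On the cells adjacent to $\theta$, with $\pm$ the sign of $\tau$, we define
\begin{equation}\label{eq:vbar}
\tilde v(t)=\dot g(t)+\Lambda(\tau)+v^\pm(y(t))-v^\pm(0),\qquad\bar v(t)=\tilde v(t)+\Gamma(\tau).
\end{equation}
Here $v^\pm$ solves \eqref{eq:corner} with $v^\pm(0)=\dot g(\theta\pm)+\Lambda(0\pm)$. We use the equation for two strands at contacts, and the equation for a single strand at all other nodes.
The layers $\Lambda$ and $\Gamma$ vanish except in the following two cases, where $\theta'$ denotes the other node of the double point.

At either node of an open point, let $G=x_\theta^V-x_{\theta'}^V$, and let $\dot\gamma_1,\dot\gamma_2$ be the velocities of $\gamma$ at the reference times of $\theta,\theta'$. We set
\begin{equation}\label{eq:Lambda}
(1-|\dot\gamma_1|^{-3})\Lambda(\tau)=-aG\,\z\int_{\pm\infty}^\tau\int_\R\frac{dx'\,dx}{(|x'\dot\gamma_2-x\dot\gamma_1|^2+a^2G^2)^{3/2}} .
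\end{equation}
This is a bounded function of $\tau/a$, Lipschitz on each half-line, and $O(a/|\tau|)$ at infinity. The right side jumps by $\chi_e\sgn(G)\,\z$ at $\tau=0$.

At the first node of a contact let $(b,\Delta,I)=(b_e,\Delta_e,I_e)$, and at the second node take the opposite vectors. We set
\[
\Gamma(\tau)=ah\int_{\pm\infty}^\tau f_0(b+x\Delta)\,dx .
\]
By \eqref{eq:offset}, $\Gamma$ jumps by $-I$ at $\tau=0$, and
\begin{equation}\label{eq:b}
ah/|b^H|=O(\varepsilon),\qquad|b^V|/|b^H|=|\varphi_e|/(\varepsilon\kappa_e),\qquad b=o(h).
\end{equation}
Moreover $\Gamma^H=O(\varepsilon)$ and $\Gamma=O\big(|b^H|/(|\tau|+|b^H|)\big)$. So the mean of $|\Gamma|$ over any interval of length at least $h$ is $o(1)$.

By Lemma \ref{lem:corner}, $1+1/C\le|\tilde v^H|\le C$. If $j$ is fine at $t$, then $\tilde v$ varies by $o(1)$ on $[t-2jh,t+2jh]$.

We next record three geometric facts, valid for all $v$ with $\|v-\bar v\|\le2r$. They follow from Lemmas \ref{lem:rosette} and \ref{lem:corner}, since $u^H=\gamma+O(r+\varepsilon)+o(1)$. The number $\delta_1>0$ below depends only on $\gamma$ and the reference times.
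\begin{enumerate}
\item[(G1)] We have $v^V=O(1)$. On each interval of length $2\delta$, there is a unit vector $n$ with $n\cdot v^H\ge1/2$ and $n\cdot\dot\gamma\ge1/2$.
\item[(G2)] Within $\delta_1$ of the first and second nodes of a double point, $v^H$ and $\dot\gamma$ take values in compact convex subsets of the open quadrants $\{x\cdot n_e>0,\ x\cdot n_e^\perp>0\}$ and $\{x\cdot n_e>0,\ x\cdot n_e^\perp<0\}$ respectively. These subsets depend only on $\gamma$.
\item[(G3)] For all other pairs of times more than $\delta$ apart, $|u^H(t')-u^H(t)|$ is bounded below independently of $r,\varepsilon,N$.
\end{enumerate}

By (G3), those other pairs contribute $O(a)$ to $\cB$ and to its derivative.
The remaining terms of $\cB$ are $ahf_a(D)$, where $D=u(\theta'+\tau')-u(\theta+\tau)$, $|\tau|,|\tau'|\le\delta_1$, and $\tau'$ runs over a grid of mesh $h$.
Let $R=|\tau|+|\tau'|$, and let $D_0$ be the value of $D$ at $R=0$. Thus $D_0=-G\z$ at an open point, and $D_0=b$ at a contact.
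By (G2), $|D^H-D_0^H|\ge R/C$, while $D-D_0=O(R)$.

At a contact the grid is $\tau+h\Z$, and we call the term $\tau'=\tau$ the \emph{colliding term}. For large $N$ we get
\begin{equation}\label{eq:D}
\begin{aligned}
|L_aD|&\ge(R+h)/C&&\text{for all noncolliding terms},\\
|D^H|&\ge(|\tau|+|b^H|)/C&&\text{for the colliding term},\\
R+a&=O(|L_aD|)&&\text{at open points}.
\end{aligned}
\end{equation}
We shall often use that $h\sum_{\tau'}(R+\ell)^{-s}\le C(|\tau|+\ell)^{1-s}$ for $\ell\ge h$ and $s=2,3$.

\subsection{Verification of the contraction hypotheses}

The first lemma bounds the residual, the second provides an inverse for the principal part of $D_vF$, and the third bounds the rest of $D_vF$.

\begin{lemma}\label{lem:Y}
$F(\bar v,\xi)=\err$.
\end{lemma}

\begin{proof}
Let $\bar u$ be the position associated with $\bar v$, and write $y=y(t)$.

\emph{The term $\cA$.} We claim that
\begin{equation}\label{eq:Aest}
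\cA(\bar v)(t)=(1-y)f_0(\tilde v(t))+\int_0^y\Phi(v^-,v^+)\,dy'+o(1).
\end{equation}
By (G1), the summands are bounded, and $f_a$ may be replaced by $f_0$.
Discard the indices with $|y_j-y|\le\sqrt a$ or $y_j\le\sqrt a$, whose total weight is $o(1)$.
If $j$ is fine, then $E_j\bar v=\tilde v(t)+o(1)$ on $[t-jh,t]$.
If $\sqrt a<y_j<y-\sqrt a$, then $|\tau|+h=o(jh)$ and $jh=o(a)$.
In that case $\bar v=v^\pm(y_j)+o(1)$ on $[t-jh,t+jh]$, outside a fraction $o(1)$ of this interval, the sign being that of the side of $\theta$.
Hence $E_j^*f_0(E_j\bar v)(t)=\Phi(v^-(y_j),v^+(y_j))+o(1)$.
Now \eqref{eq:riemann} gives \eqref{eq:Aest}.

\emph{The term $\cB$.} We claim that
\begin{equation}\label{eq:Best}
\int_m^t\cB(\bar u)=\int_0^yX^\pm\,dy'+\Gamma(\tau)+(1-|\dot\gamma(\theta^\circ)|^{-3})\Lambda(\tau)+\err .
\end{equation}
At an ordinary node, $\cB=O(a)$ and there is nothing more to prove.

At an open point, $D=-G\z+O(R)$. The part $O(R)$ of the numerator of $f_a(D)$ contributes $O(a/(|\tau|+a))$ to $\cB$, and the integral of this is $o(1)$.
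For the part $-G\z$, use the variables $\tau/a$ and $\tau'/a$. The sum has mesh $h/a\to0$, and the integrand is dominated by $O((1+R/a)^{-3})$.
Where $R/a$ is bounded, $D^H=\tau'\dot\gamma_2-\tau\dot\gamma_1+(O(\varepsilon)+o(1))R$.
So we obtain \eqref{eq:Lambda} with a vertical error $O(\varepsilon)+o(1)$.

At a contact, the noncolliding terms add up to $O(a/(|\tau|+h))$.
The ranges $|\tau|\le h/a$ and $|\tau|\ge a$ therefore contribute $O(a\log(1/a))$ to the integral.
In the remaining range put $\tau'=x|\tau|$, and give the index $1$ to the strand through $\theta$. For bounded $x$,
\[
D=|\tau|\big(x\,v_2^{\sgn x}(y)\mp v_1^\pm(y)+o(1)\big).
\]
The sum over $x$ has mesh $h/|\tau|\le a$ and is dominated by $O((1+|x|)^{-2})$.
Hence the noncolliding terms add up to $-(a/\tau)(X_1^\pm(y)+o(1))$. Since $dy=-(1+o(1))\,a\,d\tau/\tau$, their integral is $\int_0^yX_1^\pm+o(1)$.

For the colliding term, the range $|\tau|\ge h$ contributes $o(1)$, both to the integral and to $\Gamma$. For $|\tau|\le h$,
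\[
D^H=b^H+\tau\Delta+(O(\varepsilon)+o(1))\tau,\qquad D^V=b^V+O(\tau),\qquad|L_aD|=(1+o(1))|D^H| .
\]
By \eqref{eq:D}, the integral of $ah|f_a(D)-f_0(b+\tau\Delta)|$ is $O(\varepsilon\,ah/|b^H|)+o(1)$ in the horizontal component. In the vertical component it is
\[
O\Big(\frac{ah}{|b^H|}\Big(1+\varepsilon\frac{|b^V|}{|b^H|}\Big)\Big)+o(1).
\]
By \eqref{eq:b} this is an error $\err$, which proves \eqref{eq:Best}.

\emph{Conclusion.} Since $\bar v-\dot g\to0$ in $L^1$, we have $c_m+\int_m^t\cC(\bar u)=\Pi(\dot g(t))+o(1)$.
Since $\Lambda$ is vertical and concentrated near $\theta$,
\[
\Pi(\dot g)+(1-|\dot\gamma(\theta^\circ)|^{-3})\Lambda=\Pi(\dot g+\Lambda)+\err .
\]
The terms $\Gamma$ cancel in \eqref{eq:F}, and we are left with
\[
F(\bar v,\xi)=\tilde v-(1-y)f_0(\tilde v)-\Pi(\dot g+\Lambda)-\int_0^y(\Phi+X^\pm)\,dy'+\err .
\]
If $|\tau|\ge a^2$, then $y=o(1)$ and $\tilde v=\dot g+\Lambda+o(1)$, so the right side is $\err$.
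If $|\tau|\le a^2$, then $\dot g+\Lambda=v^\pm(0)+o(1)$ and $\tilde v=v^\pm(y)+o(1)$, so it is $\err$ by \eqref{eq:corner}.
\end{proof}

Let $P=\sum_j\mu_jP_j$ and $M(t)=Df_0(\bar I\tilde v(t))$.
The operator $I-MP$ preserves the horizontal and the vertical functions.

\begin{lemma}\label{lem:Z1}
If $k$ and then $N$ are large, $I-MP$ is invertible and $\|(I-MP)^{-1}\|\le C$.
\end{lemma}

\begin{proof}
The symmetric matrix $M(t)$ is bounded and its eigenvalues are at most $1-1/C$. So $B(y,t)=M(t)(I-(1-y)M(t))^{-2}$ is bounded by $C$ for $0\le y\le1$. Define
\[
S=I+\sum_j\mu_jB(y_j,\cdot)P_j .
\]
By \eqref{eq:Pj}, $\|S\|\le C$. We have
\[
S(I-MP)-I=\sum_j\mu_j\big(B(y_j)-M\big)P_j-\sum_{j,l}\mu_j\mu_lB(y_j)P_jMP_l .
\]
Apply this to $\phi$ with $\|\phi\|\le1$, and evaluate at $t$.
By \eqref{eq:Pj} and \eqref{eq:coarse}, the terms with a coarse index contribute at most $(C/k+o(1))W(t)$.
The terms with $|y_j-y_l|\le\sqrt a$ contribute $o(1)$.
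In the other terms of the double sum, $M$ may be frozen at $t$ with an error $o(1)$.
Also $j/l$ tends to $0$ or to $\infty$ there, so the kernels of $P_jP_l$ and $P_{\max(j,l)}$ differ by $o(1)$ in $L^1$.
By \eqref{eq:riemann}, the total coefficient of $\mu_jP_j\phi(t)$, for a fine $j$, is then $o(1)$ plus
\[
B(y_j)-M-(1-y_j)B(y_j)M-\int_{y_j}^1B(y)\,dy\;M .
\]
This expression vanishes, because $\int_{y_j}^1B=(I-(1-y_j)M)^{-1}-I$.
Thus $\|S(I-MP)-I\|\le C/k+o(1)$.
The matrices $B(y,t)$ and $M(t)$ commute, so the same computation applies to $(I-MP)S$. Both products are therefore invertible, and the lemma follows.
\end{proof}

For an operator $K$, let $K^{VH}$ be the block which maps horizontal functions to vertical ones, and similarly for the other blocks.

\begin{lemma}\label{lem:Z2}
For $\|v-\bar v\|\le2r$, the operator $K=D_vF(v,\xi)-(I-MP)$ satisfies
\[
\|K^{HH}\|+\|K^{VV}\|\le C(\delta+1/k)+O(r+\varepsilon)+o(1),\qquad\|K^{VH}\|=O(1),\qquad\|K^{HV}\|=o(1).
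\]
\end{lemma}

\begin{proof}
The blocks of $Df_a(x)$ obey the bounds
\begin{equation}\label{eq:blocks}
HH,\,VV:\ \frac C{|L_ax|^3},\qquad HV:\ \frac{Ca}{|L_ax|^3},\qquad VH:\ \frac{C|x^V|}{|L_ax|^4}.
\end{equation}
Let $\|\phi\|\le1$. The corresponding variation of $u$ at $\theta+\tau$ is at most $2|\tau|W$. Since $W$ increases from $m$ to $\theta$, the term $\int_m^t\cC$ contributes at most $C\delta$, and only to $K^{HH}$.

Next, $D\cA(v)\phi=\sum_j\mu_jE_j^*\big(Df_a(E_jv)E_j\phi\big)$.
For fine $j$, we have $E_jv=\tilde v(t)+O(r)+o(1)$ on $[t-jh,t]$. So the diagonal blocks of $Df_a(E_jv)$ differ from those of $M(t)$ by $O(r)+o(1)$.
The coarse indices contribute $C/k+o(1)$ to the diagonal blocks, by (G1) and \eqref{eq:coarse}.
The blocks $VH$ and $HV$ are $O(1)$ and $O(a)$, by (G1) and \eqref{eq:blocks}.

It remains to treat $\cB$ near a double point. The function $x\mapsto x(x+h)^{-ka}$ is increasing, so the variation of $D$ is at most $4RW(\theta+\tau)$.
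By \eqref{eq:D}, in the diagonal blocks the noncolliding terms vary by at most
\[
Cah\sum_{\tau'}(R+h)^{-2}\,W\le\frac{CaW}{|\tau|+h}.
\]
After integration, \eqref{eq:volterra} gives $(C/k)W(t)$. The colliding term gives at most
\[
CW(t)\int_\R\frac{ah\,|\tau|\,d\tau}{(|\tau|+|b^H|)^3}=O(\varepsilon)W(t).
\]
The block $HV$ obeys the same bounds with an extra factor $a$.

In the block $VH$ we use $D^V=D_0^V+O(R)$. The part $O(R)$ is estimated as above, up to a factor $O(1)$. The same holds for $D_0^V=b^V=o(h)$ in the noncolliding terms at a contact.
In the colliding term, $b^V$ costs an extra factor $|b^V|/|b^H|=O(1/\varepsilon)$, which leaves $O(1)$.
At an open point, $D_0^V=-G$ contributes $O\big(ah\sum_{\tau'}(R+a)^{-3}\big)=O\big(a(|\tau|+a)^{-2}\big)$, whose integral is $O(1)$.
\end{proof}

These three lemmas give the contraction.

\begin{theorem}\label{thm:contraction}
For every $\xi\in\fB$, the map $F(\cdot,\xi)$ has a zero $v_\xi=\bar v+\err$. The associated list $\Psi(\xi)$ is continuous on $\fB$.
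\end{theorem}

\begin{proof}
Set $T(v)=v-(I-MP)^{-1}F(v,\xi)$, so that $DT=-(I-MP)^{-1}K$.
With the constants chosen in the stated order, the diagonal blocks of $DT$ have norm at most $1/4$. The block $HV$ is $o(1)$, and the block $VH$ is at most some $C_1\ge1$ independent of $\varepsilon$ and $N$.
In the norm $\|\phi^H\|+\|\phi^V\|/(4C_1)$, the map $T$ is therefore $\frac12$-Lipschitz on the closed ball of radius $r/(4C_1)$ about $\bar v$.
By Lemma \ref{lem:Y} it maps this ball into itself, so it has a unique fixed point $v_\xi$ there.
The difference $\phi=v_\xi-\bar v$ satisfies
\[
\|\phi^H\|\le\tfrac14\|\phi^H\|+O(\varepsilon^2)+o(1),\qquad\|\phi^V\|\le C_1\|\phi^H\|+\tfrac14\|\phi^V\|+O(\varepsilon)+o(1).
\]
Hence $\phi=\err$.

For continuity, fix $N$ and parameterize each cell affinely by $[0,1]$.
By \eqref{eq:F} and \eqref{eq:D}, the functions $v_\xi$ are uniformly Lipschitz on the cells.
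If $\xi_n\to\xi$, every uniform limit of a subsequence of $v_{\xi_n}$ is a zero of $F(\cdot,\xi)$ in the ball above. By uniqueness it equals $v_\xi$.
\end{proof}

\begin{corollary}\label{cor:solution}
For some $\xi\in\fB$, the position $u$ associated with $v_\xi$ is a collision-free periodic solution of \eqref{eq:delay}.
\end{corollary}

\begin{proof}
At a node we have $y=1$, so $\bar v(\theta\pm)=v^\pm(1)+\Gamma(0\pm)$.
By Lemma \ref{lem:corner} and the values of the jumps of $\Lambda$ and $\Gamma$, the jumps of $\bar v$ at the nodes are given by \eqref{eq:jumps}, up to $\err$.
The same is then true of $v_\xi$. Also $u=g+\err$.
By Lemma \ref{lem:affine},
\[
\Psi(\xi)=\Psi_0(\xi)+O(\varepsilon)+o(1).
\]
Thus $\xi\mapsto\xi-(D\Psi_0)^{-1}\Psi(\xi)=\xi_*+O(\varepsilon)+o(1)$ maps $\fB$ continuously into itself. Brouwer's theorem gives a zero of $\Psi$.
There are no collisions, by (G1), (G3) and \eqref{eq:D}. Finally $u^H-\gamma=O(\varepsilon)+o(1)$ in $W^{1,1}$, so Lemma \ref{lem:unfold} applies.
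\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to read off the knot type of the solution just constructed. The precise form of Theorem \ref{thm:informal} is the following.

\begin{theorem}\label{thm:main}
Let $\mathcal K$ be a tame knot type in $\R^3$ and let $\eta>0$. There are integers $p$ and $N_0$ with the following property.
For every $N\ge N_0$, the Newtonian $N$-body problem with equal masses has a collision-free solution
\[
Q_j(t)=e^{\Omega tJ}\,U(t+2\pi j/N),\qquad j=1,\dots,N,
\]
with center of mass at the origin, where $U:\R/2\pi\Z\to\R^3$ is an analytic embedding of type $\mathcal K$. The curve $U$ winds $p$ times around the axis of rotation, and $0<|\Omega|<\eta p$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:diagram}, choose $S(p,q)$ carrying $\mathcal K$, with $q/p$ so close to $1$ that $0<1-\omega_0<\eta$.
Take $\gamma$ from Lemma \ref{lem:rosette} with $0<|\Omega_*|<\eta p$, and choose the signs $\sigma_e$ which make $\gamma$ a diagram of $\mathcal K$.
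Let $u$ be given by Corollary \ref{cor:solution}, and let $U=L_au$.
The bound on $\Omega$ holds for small $\varepsilon$, and $U$ is analytic because it comes from a collision-free solution of Newton's equations.

The center of mass is bounded, hence constant. In the rotating frame it has period $h$, and $\Omega\notin N\Z$ for large $N$. So its horizontal part vanishes. Its vertical part vanishes because $\int u^V=0$.

We first determine the projection of $u$. Consider the $C^1$ curves $(1-x)\gamma+xu^H$ for $0\le x\le1$. By convexity, they all satisfy (G1) and (G2). They also satisfy (G3), being uniformly close to $\gamma$.
By (G1), they are immersed and have no self-intersection with times at most $\delta$ apart.
By (G3), any other self-intersection lies in one of the squares $|\tau|,|\tau'|\le\delta_1$.
On such a square, (G2) shows that $(\tau,\tau')\mapsto D^H$ is a bi-Lipschitz embedding with invertible derivative. Its value at the center is small, so it has exactly one zero.
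Hence $u^H$ is isotopic to $\gamma$ through curves whose only singularities are transverse double points.

We next determine the crossings.
At an open point, the double point of $u^H$ occurs exactly at the two nodes. The difference of heights $x_\theta^V-x_{\theta'}^V$ has the sign $\sigma_e$ by the choice of $\fB$.

At a contact, $D_0=b_e$, so the zero of $D^H$ satisfies $R\le C|b_e^H|$. At that point, by (G1),
\[
D^V=b_e^V+O(|b_e^H|).
\]
By \eqref{eq:b}, the first term dominates when $\varepsilon$ is small. So $D^V$ has the sign of $\varphi_e$, which is $-\sigma_e$.
Since $D$ points from the first strand to the second, the first strand passes above the second exactly when $\sigma_e=1$.

Thus $u$ is an embedding with the prescribed diagram. The map $L_a$ is an orientation preserving linear isomorphism, so $U$ is an embedding of type $\mathcal K$.
\end{proof}

\section{Future work}\label{sec:future}

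The main remaining question is whether every knot occurs with $\Omega=0$.
In Theorem \ref{thm:main}, the small quantity is the ratio of $\Omega$ to the mean angular velocity $p$ of the bodies along the curve, and $p$ grows as $\eta$ decreases.
The rotation is essential to our argument. For $\Omega=0$, a closed planar solution of \eqref{eq:limit} has $|\dot u|=1$, and then both Lemma \ref{lem:heights} and Lemma \ref{lem:Z1} degenerate.

Our proof gives no useful bound on $N_0$. It would be interesting to know which knots occur for a fixed number of bodies, and whether near collisions can be avoided.
For a given simple knot, the approximate solution \eqref{eq:vbar} might serve as a starting point for numerical continuation toward moderate $N$ and toward $\Omega=0$. The methods of \cite{Torus,Marchal} could then be used to validate the result.

\end{document}
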